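\documentclass{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BN}{\mathsf{BN}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\bk}{\mathbf k}
\newcommand{\Kh}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
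\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\WRT}{WRT}
\DeclareMathOperator*{\colim}{colim}

\title{Khovanov Homology for Dehn Surgeries\\ and the Witten--Reshetikhin--Turaev Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a homological surgery formula. To a framed link $K\subset S^3$ and a link $L$ in its complement we attach a dg module over the derived annular Bar-Natan category, and we pair it with the module of the unlink. The resulting bigraded vector space is invariant under handle slides, so it is a Khovanov homology for links in the closed 3-manifold obtained by surgery on $K$. For negative enough framings it is finite dimensional in each quantum degree, and its Euler characteristic is the Witten--Reshetikhin--Turaev surgery sum taken over all colors. This covers all negative definite plumbings, all negative integer surgeries on positive knots, and large negative integer surgeries on every knot. In the last case we prove that the radial limits of the Euler characteristic give the Witten--Reshetikhin--Turaev invariants at every level.
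\end{abstract}

\tableofcontents

\section{Introduction}

Khovanov homology \cite{Kh} lifts the Jones polynomial of a link in $S^3$ to a bigraded vector space. The Witten--Reshetikhin--Turaev (WRT) invariants \cite{RT} extend the Jones polynomial to links in closed 3-manifolds, and lifting them as well has been a central problem since Crane and Frenkel \cite{CF}. These invariants exist only at roots of unity, where they are not visibly Euler characteristics. Gukov, Pei, Putrov and Vafa \cite{GPPV}, following Lawrence and Zagier \cite{LZ}, proposed to categorify instead integral power series whose radial limits are the WRT invariants.

Guicardi \cite{Gui} has begun a program in this direction. Its goal is a Khovanov homology for links in knot complements, from which closed 3-manifolds would be reached by a pairing
\begin{equation}\label{eq:wish}
\cH(M)\cong H_*\big(\cC(S^3\setminus O)\boxtimes\cC(S^3\setminus K)\big),
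\end{equation}
where $O$ is the unknot. The model is the surgery formula of Gukov and Manolescu \cite{GM}. The paper \cite{Gui} treats braid complements, using Verma modules, and does not construct the pairing.

Other extensions of Khovanov homology cover $I$-bundles over surfaces and their connected sums \cite{APS,Du}, and connected sums of copies of $S^1\times S^2$ \cite{Roz1,Wil}. Skein lasagna modules \cite{MWW,MN,RW} apply to links in the boundary of any 4-manifold. To our knowledge, none of these has been shown to categorify the WRT invariants of a closed hyperbolic 3-manifold.

In this paper we construct a pairing of the form \eqref{eq:wish} that does so. We work over $\kk=\mathbb F_2$. Let $K=K_1\cup\dots\cup K_c\subset S^3$ be a framed link, let $M$ be the result of surgery on it, and let $L$ be a framed link in the complement of $K$. The Khovanov complexes of all cables of $K$, together with $L$, form a dg module $\cC_{K\cup L}$ over $\mathbf S^{\otimes c}$, where $\mathbf S$ is the derived annular Bar-Natan category. With $O$ the zero-framed unlink of $c$ components, we set
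\begin{equation}\label{eq:surgery}
\cH(K,L)=H_*\big(\cC_O^{\,*}\otimes^{\mathbb L}_{\mathbf S^{\otimes c}}\cC_{K\cup L}\big).
\end{equation}

\begin{thm}\label{thm:inv}
The bigraded vector space $\cH(K,L)$ is unchanged by isotopies of $K\cup L$ and by sliding any component of $K\cup L$ over another component belonging to $K$. In particular, for fixed $K$ it depends only on the framed isotopy class of $L$ in $M$. It is multiplicative under split unions, satisfies the skein exact triangle at crossings of $L$, and is Khovanov homology when $K$ is empty.
\end{thm}

Let $p_i$ be the framing of $K_i$. Given a diagram of the underlying link, let $c_i^-$ count the negative self-crossings of $K_i$, and let $c_{ij}$ count the crossings of $K_i$ with $K_j$. Call $K$ \textbf{admissible} if, for some diagram, the form
\[
Q(\bk)=-\sum_i(p_i+2c_i^-)k_i^2-\sum_{i<j}c_{ij}k_ik_j
\]
is positive on all nonzero vectors with nonnegative real entries. Every link is admissible with negative enough framings. So is a positive knot with any negative framing, and so is every negative definite plumbing tree.

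Write $\langle K_\bk\cup L\rangle\in\Z[A^{\pm1}]$ for the Kauffman bracket with the $k_i$-th Jones--Wenzl idempotent on $K_i$. Write $\Delta_k$ for the bracket of the $k$-colored unknot.

\begin{thm}\label{thm:euler}
If $K$ is admissible, then for every $L$ the homology $\cH(K,L)$ is bounded below in the quantum grading and finite dimensional in each quantum degree. Its graded Euler characteristic is
\[
Z(K,L)=\sum_{\bk\in\Z_{\ge0}^c}\Delta_{k_1}\cdots\Delta_{k_c}\,\langle K_\bk\cup L\rangle\ \in\ \Z(\!(A^{-1})\!).
\]
\end{thm}

This is the WRT surgery sum with no cutoff on the colors. To state the precise relation, let $U$ be the $(-1)$-framed unknot and let $\xi$ be a primitive $4r$-th root of unity, $r\ge3$. For a negatively framed knot $K$, the WRT invariant \cite[Chapter 13]{Lic} is
\[
\WRT_\xi(M,L)=\left.\frac{\sum_{k=0}^{r-2}\Delta_k\langle K_k\cup L\rangle}{\sum_{k=0}^{r-2}\Delta_k\langle U_k\rangle}\right|_{A=\xi}.
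\]

\begin{thm}\label{thm:wrt}
For every knot there is a number $p_0$ with the following property. Let $K$ be this knot with a framing $p\le-p_0$. Then for every $L$ the series $Z(K,L)$ converges for $|A|>1$, and for every $\xi$ as above
\[
\lim_{\epsilon\to0^+}\frac{Z(K,L)}{Z(U,\emptyset)}\Big|_{A=\xi e^{\epsilon}}=|p|^{-1/2}\,\WRT_\xi(M,L).
\]
\end{thm}

If the knot is hyperbolic, all but finitely many of these manifolds $M$ are hyperbolic. We point out two limitations. The homology depends on the surgery link up to handle slides, and not on $M$ alone. Also, $Z$ is not the series $\hat Z$ of \cite{GPPV}. Section \ref{sec:discussion} returns to both points.

The closest earlier work is the 2-handle formula of Manolescu and Neithalath \cite{MN}, and its reformulation as a Kirby color by Hogancamp, Rose and Wedrich \cite{HRW1}. Formula \eqref{eq:surgery} is a derived version of theirs. The idea of a chain-level version of lasagna modules goes back to \cite{MWW}. Derived annular categories were introduced by Gorsky, Hogancamp and Wedrich \cite{GHW}, and derived Bar-Natan categories of surfaces in \cite{HRW2}. What we add is a homotopy coherent cabling construction, handle slide invariance at that level, and the finiteness and decategorification theorems. The main point is that the derived Kirby color is an iterated extension of Cooper--Krushkal projectors \cite{CK}. Its $k$-th layer is a tensor product over a Hochschild homology algebra, and that algebra has Euler characteristic $1$.

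\subsection*{Summary}
\begin{itemize}
\item Section \ref{sec:prelim} recalls Bar-Natan's category and its trace.
\item Section \ref{sec:compl} constructs the module of a link complement.
\item Section \ref{sec:surgery} defines the pairing and proves Theorem \ref{thm:inv}.
\item Section \ref{sec:ext} filters the Kirby color by projectors and proves Theorem \ref{thm:euler}.
\item Section \ref{sec:roots} proves Theorem \ref{thm:wrt}.
\item Section \ref{sec:example} computes in low degrees for surgery on the unknot.
\item Section \ref{sec:discussion} lists what remains open.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Complexes of $\kk$-vector spaces carry a homological grading $t$ and a quantum grading $q$, both with values in $\frac12\Z$. The differential has degree $t$. A monomial in $t,q$ denotes the corresponding upward shift. Euler characteristics $\chi$ are taken at $t^{1/2}=\sqrt{-1}$ and are expressed in the variable $A=t^{1/2}q^{-1/2}$.

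Let $\Vect$ be the derived category of such complexes. Calligraphic categories are cocomplete dg categories, that is, presentable stable $\infty$-categories linear over $\Vect$. Functors between them preserve colimits, and tensor products are those of \cite{Lur}. All Hom spaces are bigraded complexes, and all tensor products of modules and all coends are derived.

\subsection{Bar-Natan's Category}
Let $\BN(m,n)$ be the graded category of flat tangles from $m$ to $n$ points and dotted cobordisms, with the relations of \cite[\S11.2]{BN}. A saddle has degree $q$ and a dot has degree $q^2$. A circle is isomorphic to $q\oplus q^{-1}$. We write $\one_m$ for the identity tangle, and $\phi(X)$ for the value of the planar closure of $X\in\BN(m,m)$. We use three facts.
\begin{itemize}
\item[(B1)] Hom spaces between tangles without circles are finite dimensional and nonnegatively graded. Their degree zero part is spanned by identity maps.
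\item[(B2)] The reflection of a flat tangle is its left and right adjoint, up to shifts in $q$. Hence a finite complex $X$ over $\BN(m,m)$ has an adjoint $X^\vee$. We have $\phi(X)=q^{-m}\Hom(\one_m,X)$ and $\phi(X^\vee)\cong\phi(X)^*$.
\item[(B3)] A tangle diagram $T$ has a complex $\Kh T$, built by planar composition from
\[
\Kh{\text{crossing}}=\big[\,t^{-1/2}q^{1/2}(B\text{-smoothing})\longrightarrow t^{1/2}q^{-1/2}(A\text{-smoothing})\,\big].
\]
Its homotopy type is an invariant of framed tangles, and a positive curl multiplies it by $t^{1/2}q^{-3/2}$. Dotted tangle cobordisms induce chain maps. Up to homotopy, these depend only on the isotopy class of the cobordism and respect planar composition \cite[\S8]{BN}.
\end{itemize}
In \cite{BN} the last statement is proved up to sign, which is why we work over $\mathbb F_2$. Orientations enter there only through overall grading shifts. For a link, $\chi\Kh L$ is the Kauffman bracket, and the homology of $\Kh L$ is Khovanov homology up to reversing and shifting gradings.

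\subsection{Traces}
Let $\cB(m,n)$ be the derived category of modules over $\BN(m,n)$. These form a 2-category $\cB$ with objects $m\ge0$. A module or bimodule over $\cB$ is a family of categories indexed by these objects. For a bimodule $\cM$, let $\Tr(\cM)$ be the colimit of the cyclic bar construction. It receives functors $\tr\colon\cM(m,m)\to\Tr(\cM)$, and is universal for coherent isomorphisms $\tr(aX)\cong\tr(Xa)$.

By (B2), the monoidal category $\bigoplus_{m,n}\cB(m,n)$ is generated by compact dualizable objects. This has two standard consequences; see \cite[\S3]{BZN} and \cite[\S3]{GKRV}.
\begin{itemize}
\item[(T1)] If a linear functor between compactly generated $\cB$-modules preserves compact objects, then its right adjoint is linear and preserves colimits.
\item[(T2)] If $\cM$ is compactly generated, then $\Tr(\cM)$ is compactly generated by the objects $\tr X$ with $X$ compact. For such $X\in\cM(m,m)$ and any $Y\in\cM(n,n)$,
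\begin{equation}\label{eq:hom}
\Hom(\tr X,\tr Y)\simeq\int^{a\in\BN(m,n)}\Hom(aX,Ya).
\end{equation}
\end{itemize}
Indeed, the lax linear structure on a right adjoint is invertible on dualizable objects, which gives (T1). By (T1), the right adjoints of the face maps in the bar construction satisfy base change. So the monad $\tr^R\tr$ is computed from the first two face maps, which gives (T2). The right side of \eqref{eq:hom} is the Hom complex of the derived horizontal trace of \cite{GHW}.

We put $\cS_0=\Tr(\cB)$ and $O^k=\tr(\one_k)$, pictured as $k$ concentric circles in an annulus. A flat tangle $X\in\BN(m,m)$ with at most $k$ through-strands factors through at most $k$ points. By cyclicity and induction, $\tr X$ is then a sum of shifts of $O^j$ with $j\le k$. Thus $\cS_0$ is the category of right modules over the full dg subcategory $\mathbf S$ on the objects $O^k$. A functor $\cS_0\to\Vect$ is the same as a left $\mathbf S$-module. Planar closure is cyclic, so it defines such a functor, again called $\phi$.

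\section{Link Complements}\label{sec:compl}

Functoriality up to homotopy does not by itself make the cables of a knot into a dg module over $\mathbf S$. We obtain the higher homotopies by building the module from braids, where they are unique.

\subsection{Ribbons}
We consider framed tangles in a disc whose components are blue or red. Blue components are oriented and will be cabled. Red components stay as they are. For such a tangle $T$, let $\cD_T$ be the direct sum, over all ways of replacing each blue endpoint by a finite number of points, of the derived Bar-Natan categories of the disc. It depends only on the boundary of $T$. Each blue endpoint gives an action of $\cB$ on $\cD_T$.

Let $\cB_T$ be the tensor product of one copy of $\cB$ for each blue arc and one copy of $\cS_0$ for each blue circle. The two ends of an arc act on its copy of $\cB$ from the two sides. We will construct a functor
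\[
\cC_T\colon\cB_T\longrightarrow\cD_T
\]
that is linear for the actions at all blue endpoints.

Let $\mathbf a$ be a choice of flat tangle for each blue component. Thicken each blue component to a ribbon using its framing, and draw the chosen tangle on it. Call the result $T(\mathbf a)$. When $T$ has no blue circles, (B3) makes $\mathbf a\mapsto\Kh{T(\mathbf a)}$ a linear functor $h_T$ to the homotopy category of $\cD_T$. It respects the defining relations of $\BN$, because each relation takes place in a ball that can be moved away from the crossings. Sliding $\mathbf a$ along the ribbons is a framed isotopy, so it causes no grading shift.

\begin{lem}\label{lem:braids}
Let $T$ be a framed braid, with any colors and orientations. Then $h_T$ lifts to a linear functor $\cC_T$, uniquely up to isomorphism. Isotopic framed braids give isomorphic functors.
\end{lem}
\begin{proof}
Consider the full subcategory of $\cD_T$ on the objects $\Kh{T(\mathbf a)}$. It is stable under attaching flat tangles at the blue endpoints. Slide $\mathbf a$ to one end of the braid. This writes $\Kh{T(\mathbf a)}$ as a flat tangle composed with the complex of a cabled framed braid. The latter complex is invertible and depends only on the boundary points. So the Hom complex between two objects of our subcategory is a Hom space between flat tangles, and its cohomology lies in homological degree zero.

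The mapping spaces of this subcategory are therefore discrete, as are those of $\BN$. Linear functors between such categories, and isomorphisms between them, are the same as their ordinary counterparts on homotopy categories. Hence $h_T$ lifts uniquely, and we extend the lift by colimits.

An isotopy from $T$ to $T'$ carries the ribbons along and gives homotopy equivalences $\Kh{T(\mathbf a)}\simeq\Kh{T'(\mathbf a)}$. These are linear. They are also natural, since performing a flat cobordism before or after the isotopy gives isotopic cobordisms. So they form an isomorphism $h_T\cong h_{T'}$, which lifts for the same reason.
\end{proof}

\subsection{Gluing}
Suppose a diagram $T$ is obtained by gluing $T'$ and $T''$ along points of which $s$ are blue. Then
\[
\cB_T\simeq\cB_{T'}\otimes_{\cB^{\otimes s}}\cB_{T''}.
\]
Here arcs concatenate through $\cB\otimes_\cB\cB\simeq\cB$, and a closed chain of arcs gives $\Tr(\cB)$. Planar gluing of flat tangles is balanced, so it gives a functor $\cD_{T'}\otimes_{\cB^{\otimes s}}\cD_{T''}\to\cD_T$. These gluing functors are associative, with all coherences, because they come from operations on ordinary categories.

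\begin{defn}
For a single crossing, let $\cC_T$ be the functor of Lemma \ref{lem:braids}. For a crossingless diagram, let it be the functor that draws flat tangles on the ribbons. For an arbitrary diagram, cut it into such pieces, take the relative tensor product of their functors, and compose with planar gluing.
\end{defn}

By construction, $\cC_T$ sends $\mathbf a$ to $\Kh{T(\mathbf a)}$, where on a blue circle we feed in $\tr$ of the flat tangle. By continuity the same holds when $\mathbf a$ consists of complexes.

\begin{prop}\label{prop:cable}
\begin{enumerate}
\item[(i)] Up to isomorphism, $\cC_T$ depends only on the framed isotopy class of $T$.
\item[(ii)] Suppose $T$ is obtained from $T_0$ by doubling a blue arc, where the new copy is blue or red. Merge the two parallel ribbons into one. Then $\cC_T$ becomes the composite of $\cC_{T_0}$ with the operation of placing two flat tangles side by side. For a red copy, the second tangle is $\one_1$.
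\end{enumerate}
\end{prop}
\begin{proof}
If $T$ is a framed braid, the glued functor induces $h_T$ on homotopy categories, since the maps in (B3) respect planar composition. So it agrees with the functor of Lemma \ref{lem:braids}.

Framed isotopy is generated by planar isotopy, the second and third Reidemeister moves, and the cancellation of opposite curls. The two sides of each local move are isotopic framed braids, so they have isomorphic functors. Gluing in the rest of the diagram proves (i).

Both sides of (ii) are compatible with gluing, and they agree on crossingless pieces. It remains to treat one crossing of $T_0$. There $T$ is a braid on at most four strands, and both sides lift $h_T$. Lemma \ref{lem:braids} applies again.
\end{proof}

Now color $K$ blue and $L$ red. We obtain an invariant
\[
\cC_{K\cup L}\colon\cS_0^{\otimes c}\longrightarrow\Vect,
\]
which is the module of the introduction. For the zero-framed unlink it is $\phi^{\otimes c}$.

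\section{Surgery}\label{sec:surgery}

\subsection{The Kirby Color}
\begin{defn}
Let $\phi^R$ be the right adjoint of $\phi\colon\cS_0\to\Vect$. The \textbf{Kirby color} is $\omega=\phi^R(\kk)$. We define
\[
\cH(K,L)=H_*\big(\cC_{K\cup L}(\omega,\dots,\omega)\big).
\]
\end{defn}

Since $\Hom(O^k,\omega)=\phi(O^k)^*$, the object $\omega$ is the right $\mathbf S$-module dual to the module of the unknot. So this definition is \eqref{eq:surgery}.

Any autoequivalence of $\cS_0$ that commutes with $\phi$ fixes $\omega$. This applies to moving the point at which a blue circle is cut open. It also applies to reversing its orientation, which rotates flat tangles by $\pi$ and does not change their closures as abstract curves. Hence $\cH(K,L)$ does not depend on these choices.

\subsection{Handle Slides}
Let $\cG=\bigoplus_{m,n,l}\cB(m,n+l)$. Picture it as a sector of an annulus, with $m$ and $n$ points on the two radial sides and $l$ points on the outer boundary. It has three commuting actions of $\cB$. Taking the trace for the radial actions gives a $\cB$-module
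\[
\Tr(\cG)=\bigoplus_l\cS_l,
\]
whose summand $l=0$ is $\cS_0$. A flat tangle $b\in\BN(0,l)$ acts on $P\in\cS_0$ by drawing $b$ outside $P$. Filling in the hole of the annulus defines a linear functor $\Phi\colon\bigoplus_l\cS_l\to\bigoplus_l\cB(0,l)$ extending $\phi$.

\begin{lem}\label{lem:absorb}
The right adjoint of $\Phi$ is the linear functor $b\mapsto b\cdot\omega$.
\end{lem}
\begin{proof}
By (T2), $\Phi$ preserves compact objects. By (T1), its right adjoint is linear. Therefore $\Phi^R(b)=\Phi^R(b\cdot\kk)\cong b\cdot\phi^R(\kk)$.
\end{proof}

Next we use two sectors. Gluing them gives an equivalence
\begin{equation}\label{eq:sectors}
\cG\otimes_\cB\cG\simeq\bigoplus_{m,n,l,l'}\cB(m,n+l+l').
\end{equation}
To see this, fix $m$ and $l$ and bend the $l$ points downward. This identifies $\bigoplus_n\cB(m,n+l)$ with the representable module $\bigoplus_n\cB(m+l,n)$. Tensoring with a representable module is evaluation, which gives \eqref{eq:sectors}.

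Let $\cS'=\Tr(\cG\otimes_\cB\cG)$. It describes an annulus cut along two radial seams, with one group of marked points on the outer boundary of each sector. The two groups make $\cS'$ a $\cB$-bimodule. Filling in the hole gives a bimodule functor $\Phi'\colon\cS'\to\cB$.

By \eqref{eq:sectors} and cyclicity of the trace, erasing either seam identifies $\cS'$ with $\bigoplus_{l,l'}\cS_{l+l'}$. Either identification turns $\Phi'$ into $\Phi$. Under the $i$-th one, the rule $(P,b)\mapsto b\cdot P$ becomes a bimodule functor
\[
N_i\colon\cS_0\otimes\cB\longrightarrow\cS'\qquad(i=1,2).
\]
It draws $P$ around the hole, and draws $b$ on a ribbon joining the two groups of points across the $i$-th seam. Thus in $N_1$ and $N_2$ the ribbon passes on opposite sides of the hole. Applying Lemma \ref{lem:absorb} through each identification, we find isomorphisms of bimodule functors
\begin{equation}\label{eq:slide}
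N_1(\omega,-)\cong(\Phi')^R\cong N_2(\omega,-).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
Isotopy invariance is Proposition \ref{prop:cable}(i).

Suppose we slide a component $J$ over $K_1$. After an isotopy along the band, there is a disc in a blackboard-framed diagram that meets the link in two disjoint arcs. One is an arc of $K_1$, and the other is a turnback of $J$ beside it.

First let $J$ be blue. The Bar-Natan category of this disc is \eqref{eq:sectors}, with $K_1$ entering and leaving through the radial sides. Glue an arbitrary object of it to the functor of the outside tangle, and put $\omega$ on all other blue components. The outside arc of $K_1$ closes the two sectors up to $\cS'$. The outside arc of $J$ then takes the trace of the bimodule $\cS'$. So we obtain a functor
\[
\Theta\colon\Tr(\cS')\longrightarrow\Vect.
\]
Let the first seam be the one inside the disc. The second seam is then the outside arc of $K_1$.

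The original diagram has the functor $\Theta\circ\Tr(N_1)$, viewed as a functor of the colors on $K_1$ and $J$. In $N_2$, the ribbon of $J$ joins the ribbon of $K_1$ inside the disc, runs beside it across the second seam, and leaves it again. By Proposition \ref{prop:cable}(ii), $\Theta\circ\Tr(N_2)$ is the functor of the diagram in which $J$ follows a parallel copy of the outside arc of $K_1$. This is the diagram after the slide. Once $\omega$ is placed on $K_1$, the two functors are isomorphic by \eqref{eq:slide}.

If $J$ is red, take $l=l'=1$, omit the last trace, and evaluate \eqref{eq:slide} at $\one_1$. The argument is otherwise the same.

Two framed links in the complement of $K$ are isotopic in $M$ exactly when they are related by isotopies and slides over $K$. This proves invariance in $M$. The functor of a split diagram is the tensor product of the functors of its parts, which gives multiplicativity. The complex of a red crossing is a cone and gluing is exact, which gives the skein triangle. When $K$ is empty, $\cC_L=\Kh L$.
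\end{proof}

\section{Iterated Extensions}\label{sec:ext}

Call a dg algebra \textbf{connected} if its cohomology is finite dimensional in each $q$-degree, vanishes in negative $q$-degrees, and is $\kk$ in $q$-degree zero.

\subsection{Projectors}
We recall the projector of \cite{CK,Roz2} in the form we need. Call a tangle in $\BN(k,k)$ \emph{lower} if it has fewer than $k$ through-strands. Restrict the module $\Hom(-,\one_k)$ to the lower tangles without circles, and take its minimal projective resolution. This gives a complex $R_k$ of lower tangles with a map to $\one_k$. Put
\[
P_k=\Cone(R_k\to\one_k).
\]
By (B1), the term of $P_k$ in homological degree $-s$ is a finite sum of objects $q^da$ with $d\ge s$. By construction, $\Hom(b,P_k)\simeq0$ for every lower $b$. By adjunction, $P_ka\simeq0$ and $aP_k\simeq0$ whenever $a$ has fewer than $k$ through-strands.

Three consequences follow.
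\begin{itemize}
\item The Euler characteristic of $P_k$ is the Jones--Wenzl idempotent, expanded in powers of $q$.
\item The algebra $\cE_k=\End(P_k)\simeq\Hom(\one_k,P_k)$ is connected. So $\phi(P_k)=q^{-k}\cE_k$ lies in $q$-degrees at least $-k$, and has Euler characteristic $\Delta_k$.
\item A positive crossing of two of the $k$ strands acts on $P_k$ as the shift $t^{1/2}q^{-1/2}$. The cable of a positive curl is a full twist with a curl on each strand. It therefore acts as the shift
\begin{equation}\label{eq:twist}
t^{k^2/2}q^{-k(k+2)/2}.
\end{equation}
\end{itemize}

\subsection{The Layers of the Kirby Color}
Put $\Pi_k=\tr(P_k)$ and $\Lambda_k=\End(\Pi_k)$.

\begin{prop}\label{prop:layers}
The Kirby color is the colimit of a sequence $0=\omega_{-1}\to\omega_0\to\omega_1\to\cdots$ with
\[
\Cone(\omega_{k-1}\to\omega_k)\simeq W_k\otimes_{\Lambda_k}\Pi_k
\]
for certain right $\Lambda_k$-modules $W_k$. Moreover:
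\begin{enumerate}
\item[(a)] $\Lambda_k$ is connected and $\chi(\Lambda_k)=1$;
\item[(b)] $W_k\simeq\phi(P_k)$ as a complex.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cS^{\le k}\subset\cS_0$ be the subcategory generated under colimits and shifts by $O^0,\dots,O^k$. Let $\omega_k\to\omega$ be the universal map from an object of $\cS^{\le k}$. The objects $O^k$ are compact generators, so $\omega=\colim\omega_k$. The cone $\gamma_k$ of $\omega_{k-1}\to\omega_k$ lies in $\cS^{\le k}$ and is right orthogonal to $\cS^{\le k-1}$.

The cone of $O^k\to\Pi_k$ lies in $\cS^{\le k-1}$. For $j<k$, formula \eqref{eq:hom} gives
\[
\Hom(O^j,\Pi_k)\simeq\int^{a\in\BN(j,k)}\Hom(a,P_ka)\simeq0.
\]
So $\Pi_k$ is the projection of $O^k$ to the right orthogonal of $\cS^{\le k-1}$ in $\cS^{\le k}$. It is a compact generator of that orthogonal. Hence $\gamma_k\simeq W_k\otimes_{\Lambda_k}\Pi_k$, where $W_k=\Hom(\Pi_k,\gamma_k)\simeq\Hom(O^k,\gamma_k)$.

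(a) We have
\[
\Lambda_k\simeq\Hom(O^k,\Pi_k)\simeq\int^{a\in\BN(k,k)}\Hom(a,P_ka).
\]
The map $b\to P_kb$ is the localization of $\cB(k,k)$ away from the lower tangles. So $(a,b)\mapsto\Hom(a,P_kb)$ is the Hom bimodule of the dg quotient by those tangles. A dg quotient $\bar C$ of $C$ satisfies $\bar C\otimes_C\bar C\simeq\bar C$. Hence the coend is the Hochschild homology of the quotient. The quotient is generated by $\one_k$, whose endomorphism algebra there is $\cE_k$. Thus $\Lambda_k\simeq HH_*(\cE_k)$ as a complex.

Let $\cE_k^+$ be the part of $\cE_k$ in positive $q$-degree. The normalized Hochschild complex has terms $\cE_k\otimes(t^{-1}\cE_k^+)^{\otimes s}$ for $s\ge0$. It is therefore connected, and its Euler characteristic is $\chi(\cE_k)/(1+\chi(\cE_k^+))=1$.

(b) Let $P_{k,s}$ be the finite subcomplex of $P_k$ in homological degrees at least $-s$. Define a functor $\cS_0\to\Vect$ by
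\[
F(Y)=\colim_s\ \Hom(\tr P_{k,s}^\vee,\,Y).
\]
It preserves colimits. For $j<k$, formula \eqref{eq:hom} and adjunction give
\[
F(O^j)\simeq\colim_s\int^{a\in\BN(k,j)}\Hom(aP_{k,s}^\vee,a)\simeq\int^{a\in\BN(k,j)}\Hom(a,aP_k)\simeq0.
\]
So $F$ vanishes on $\cS^{\le k-1}$. All terms of $P_{k,s}^\vee$ other than $\one_k$ are lower. So $F$ agrees with $\Hom(O^k,-)$ on the right orthogonal of $\cS^{\le k-1}$. Finally $F(\omega_k)\simeq F(\omega)$, because $\tr P_{k,s}^\vee$ lies in $\cS^{\le k}$. Together with (B2), these facts give
\[
W_k\simeq F(\gamma_k)\simeq F(\omega_k)\simeq F(\omega)\simeq\colim_s\ \phi(P_{k,s}^\vee)^*\simeq\phi(P_k).\qedhere
\]
\end{proof}

\subsection{Finiteness}
\begin{proof}[Proof of Theorem \ref{thm:euler}]
Apply Proposition \ref{prop:layers} to each component of $K$. The complex computing $\cH(K,L)$ acquires an exhaustive increasing filtration with layers
\begin{equation}\label{eq:layer}
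W_\bk\otimes_{\Lambda_\bk}C_\bk,\qquad C_\bk=\cC_{K\cup L}(\Pi_{k_1},\dots,\Pi_{k_c}).
\end{equation}
Here $W_\bk$ and $\Lambda_\bk$ are the tensor products over the components. The complex $C_\bk$ is that of the $\bk$-cable with projectors inserted, together with $L$.

We first bound $C_\bk$ from below. Take a diagram of $K$ as in the definition of admissibility, and add $L$ to it. Let $c_{ii}$ be the number of self-crossings of $K_i$ and let $w_i$ be their sum of signs, so that $w_i-c_{ii}=-2c_i^-$. By \eqref{eq:twist}, correcting the blackboard framing shifts the $q$-degree by
\[
\tfrac12\sum_i(w_i-p_i)k_i(k_i+2).
\]

Fix one term of each projector. Its $q$-shift is nonnegative. Write $|\bk|=\sum k_i$, and let $C$ denote constants that depend only on the diagram, and not on the framings of $K$. The all-$A$ smoothing of the cable has $q$-shift at least
\[
-\tfrac12\sum_ic_{ii}k_i^2-\tfrac12\sum_{i<j}c_{ij}k_ik_j-C(|\bk|+1).
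\]
It has at most $C(|\bk|+1)$ circles, because the all-$A$ smoothing of one cabled crossing contains no closed circle. Changing one smoothing from $A$ to $B$ raises the shift by one and adds at most one circle. So no other smoothing reaches a lower $q$-degree.

The module $W_\bk$ lies in degrees at least $-|\bk|$, and $\Lambda_\bk$ is connected. By the normalized bar complex, the layer \eqref{eq:layer} lies in $q$-degrees at least
\begin{equation}\label{eq:bound}
\tfrac12Q(\bk)-\sum_ip_ik_i-C(|\bk|+1).
\end{equation}
The shifts in each projector tend to infinity, so $C_\bk$ and $W_\bk$ are finite dimensional in each $q$-degree. The same bar complex shows that the layer is too, and that its Euler characteristic is
\[
\frac{\chi(W_\bk)\,\chi(C_\bk)}{\chi(\Lambda_\bk)}=\Delta_{k_1}\cdots\Delta_{k_c}\langle K_\bk\cup L\rangle.
\]
Admissibility gives $Q(\bk)\ge\kappa|\bk|^2$ for some $\kappa>0$. So \eqref{eq:bound} tends to infinity with $\bk$, and only finitely many layers meet each $q$-degree.
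\end{proof}

\begin{cor}
Fix the diagram of $K\cup L$ and a number $d$. If the framings of $K$ are negative enough, then $\cH(K,L)$ agrees with the homology of $\Kh L$ in $q$-degrees at most $d$.
\end{cor}
\begin{proof}
The layer $\bk=0$ is $\Kh L$. For $\bk\ne0$, the bound \eqref{eq:bound} tends to infinity uniformly as all $p_i\to-\infty$.
\end{proof}

Write $\mathcal P(K,L)$ for the Poincar\'e series of $\cH(K,L)$, a Laurent series in $q^{1/2}$ over $\Z[t^{\pm1/2}]$.

\begin{cor}
If $K$ is a negative definite plumbing tree with $c$ vertices, then $\mathcal P(K,\emptyset)/\mathcal P(U,\emptyset)^c$ is an invariant of the oriented 3-manifold $M$.
\end{cor}
\begin{proof}
In the standard diagram, $-Q$ is the plumbing form, so $K$ is admissible. By Neumann \cite{Neu}, two such trees for $M$ are related by blowing up and down $(-1)$-vertices. Up to handle slides, a blow-up adds a split copy of $U$. Now apply Theorem \ref{thm:inv}. The division makes sense because the leading coefficient of $\mathcal P(U,\emptyset)$ is a monomial, by Example \ref{ex:U}.
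\end{proof}

\section{Roots of Unity}\label{sec:roots}

In this section $K$ is a knot with framing $p<0$. Put $n=k+1$ and $v=A^{-4}$. Let $J_n$ be $\langle K_k\cup L\rangle/\Delta_k$, computed with the zero framing on $K$. Then
\begin{equation}\label{eq:Zsum}
Z(K,L)=\sum_{n\ge1}\big((-1)^{n-1}A^{n^2-1}\big)^p\,\Delta_{n-1}^2\,J_n.
\end{equation}
We estimate $J_n$ near roots of unity with the $R$-matrix state sum. The method is in the spirit of Garoufalidis and L\^e \cite{GL}.

\subsection{The State Sum}
Present $K$ as the closure of a braid with $e$ crossings, cut it open, and put $L$ in general position. Below, constants $C$ depend only on this braid. Constants $C'$ may also depend on $L$ and $r$.

Up to sign, $J_n$ is the state sum of \cite{KM}. We use the entries in the form given in \cite[\S3]{Park}. A state labels the edges of $K$ by integers in $[0,n-1]$, with $0$ on the two open edges, and labels the edges of $L$ by $0$ or $1$. Let $m$ be the largest label on $K$.

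At a self-crossing of $K$, an amount $l\ge0$ passes from a strand labeled $i$ to a strand labeled $j$. For either sign of crossing, the weight with the framing factor removed has the form
\begin{equation}\label{eq:weight}
\pm A^{u}\binom il_{\!v}\ \prod_{s=1}^l(1-v^{\,n-j-s}),\qquad|u|\le Cn(m+1).
\end{equation}
At a crossing with $L$, the label on $K$ changes by at most one. The product of all weights other than \eqref{eq:weight} is a sum of at most $C'$ monomials $\pm A^u$ with $|u|\le C'n$. The total weight of a fixed state is a Laurent polynomial in $A$ and $A^n$.

There are at most $C'(m+1)^{C'}$ states with a given $m$. Following $K$ from its open end, where the label is zero, we see that
\begin{equation}\label{eq:jumps}
m\le C'+\sum l,
\end{equation}
where the sum is over the self-crossings.

\begin{lem}\label{lem:estimate}
There are constants $\delta>0$ and $C_0$, depending only on the braid, such that the following hold for every $L$, every $\xi$, and all small enough $\epsilon\ge0$.
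\begin{enumerate}
\item[(i)] If $rn\epsilon\le\delta$, then $|J_n(\xi e^\epsilon)|\le C'$. Moreover, $J_n(\xi e^\epsilon)-J_n(\xi)\to0$ uniformly as $n\epsilon\to0$.
\item[(ii)] If $rn\epsilon>\delta$, then $|J_n(\xi e^\epsilon)|\le C'n^{C'}e^{C'\epsilon n}e^{C_0\epsilon n^2}$.
\end{enumerate}
\end{lem}
\begin{proof}
At $A=\xi e^\epsilon$, the number $v$ is $e^{-4\epsilon}$ times a primitive $r$-th root of unity. So for $|z|\le1$,
\begin{equation}\label{eq:block}
\Big|\prod_{s=0}^{r-1}(1-zv^s)-(1-z^r)\Big|\le C'\epsilon.
\end{equation}
Grouping factors in blocks of $r$, we get $|\prod_{s<i}(1+zv^s)|\le2^r3^{i/r}$ for $|z|=1$ and small $\epsilon$. The coefficient of $z^l$ in this product is $v^{l(l-1)/2}\binom il_v$. By Cauchy's estimate,
\[
\Big|\binom il_{\!v}\Big|\le2^r3^{m/r}\exp(2\epsilon nm).
\]
Next apply \eqref{eq:block} with $z=v^s$ and $0\le s\le n$. Then $z^r=\exp(-4rs\epsilon)$. So each block of $r$ consecutive factors of the product in \eqref{eq:weight} has absolute value at most
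\[
\eta=\min(2,\ 4rn\epsilon+C'\epsilon).
\]
Altogether, the weight of a state is bounded by
\begin{equation}\label{eq:statebound}
C'\exp(C'\epsilon n+C\epsilon nm)\ 3^{em/r}\ \eta^{\sum\lfloor l/r\rfloor}.
\end{equation}

Choose $\delta>0$ so small that $5\delta\,3^e\exp(C\delta)\le\frac12$. Suppose $rn\epsilon\le\delta$. Then $\eta\le5\delta$ for small $\epsilon$, and \eqref{eq:jumps} bounds \eqref{eq:statebound} by $C'2^{-m/r}$. This bound is summable over all states and is independent of $n$ and $\epsilon$. The weight of each fixed state differs from its value at $\epsilon=0$ by $O(n\epsilon)$. Dominated convergence gives (i).

Suppose instead that $rn\epsilon>\delta$. Since $l\le m<n$ and $\eta\le2$, the last two factors of \eqref{eq:statebound} together are at most $6^{en/r}$. Also $n/r<\epsilon n^2/\delta$. This gives (ii), with $C_0=C+e(\log6)/\delta$.
\end{proof}

\subsection{Radial Limits}
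\begin{proof}[Proof of Theorem \ref{thm:wrt}]
Choose $p_0>C_0$ so large that $K$ is admissible for $p\le-p_0$. By \eqref{eq:weight}, the sum of the absolute values of the coefficients of $J_n$ grows at most exponentially in $n$. By \eqref{eq:bound}, the $A$-degree of the $n$-th term of \eqref{eq:Zsum} tends to $-\infty$ quadratically. So the power series $Z(K,L)$ converges for $|A|>1$, and it equals the sum \eqref{eq:Zsum} there.

Let $f(n)$ be the $n$-th term of \eqref{eq:Zsum} at $A=\xi$. We recall why it is periodic. Let $S_k$ be the Chebyshev polynomials, extended to all integers by their recursion. Let $g(n)$ be the bracket at $\xi$ of $K\cup L$ with $K$ cabled by $S_{n-1}$. Then $g(-n)=-g(n)$. A link with a component cabled by a multiple of $S_{r-1}$ has bracket zero at $\xi$, and $S_{r-1}$ divides $S_{r-1+j}+S_{r-1-j}$. So $g(r+j)=-g(r-j)$. The same two identities hold for $\Delta_{n-1}$. Hence $f(n)=\Delta_{n-1}g(n)$ is even and $2r$-periodic, and vanishes at multiples of $r$. Its mean value is
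\[
\bar f=\frac1r\sum_{k=0}^{r-2}\Delta_k\langle K_k\cup L\rangle\Big|_{A=\xi}.
\]

Now set $A=\xi e^\epsilon$. The framing factor in \eqref{eq:Zsum} is $\exp(-|p|\epsilon(n^2-1))$ times its value at $\xi$. Since $\xi^4\ne1$, we have $|\Delta_{n-1}|\le C'\exp(2\epsilon n)$. Also $\Delta_{n-1}$ approaches its value at $\xi$ uniformly as $n\epsilon\to0$.

By Lemma \ref{lem:estimate}(ii) and $|p|>C_0$, the terms with $rn\epsilon>\delta$ have total size $o(1)$. By part (i), so do the remaining terms with $n>\epsilon^{-2/3}$. For $n\le\epsilon^{-2/3}$, part (i) shows that the $n$-th term is $\exp(-|p|\epsilon n^2)(f(n)+o(1))$, uniformly in $n$. Summing over each residue class modulo $2r$, we obtain
\[
\lim_{\epsilon\to0^+}\sqrt\epsilon\,Z(K,L)=\frac12\sqrt{\frac\pi{|p|}}\ \bar f.
\]
The same formula holds for $U$, where $J_n=1$. For $U$ the mean value is a nonzero Gauss sum \cite[Chapter 13]{Lic}. Dividing the two limits proves the theorem.
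\end{proof}

\section{An Example}\label{sec:example}

\begin{ex}\label{ex:U}
\textbf{Surgery on $U$.} By \eqref{eq:twist}, the $k$-th layer \eqref{eq:layer} for $U$ has a one-dimensional part of lowest $q$-degree, in bidegree $t^{-k^2/2}q^{k(k-2)/2}$. The layer $k=0$ is $\kk$. For $k=1$ we have $\cE_1=\kk[X]/X^2$, so that layer moves in steps of $q^2$. For degree reasons no differential connects the lowest classes, and
\[
\mathcal P(U,\emptyset)=t^{-1/2}q^{-1/2}+1+t^{-2}+O(q).
\]

Now let $L$ be a zero-framed meridian of $U$. One slide turns it into a split unknot with framing $+1$. So Theorem \ref{thm:inv} gives
\[
\mathcal P(U,L)=t^{1/2}q^{-3/2}(q^{-1}+q)\,\mathcal P(U,\emptyset)=q^{-3}+(t^{1/2}+t^{-3/2})q^{-5/2}+\cdots.
\]
We can check this without sliding. The all-$A$ smoothing of the Hopf link cabled by $(k,1)$ has $k+1$ circles and shift $t^kq^{-k}$. It gives the lowest class of the $k$-th layer, in bidegree $t^{k-k^2/2}q^{k(k-4)/2-1}$. For $k=2,1,3$ these are exactly the three terms above. Note that the slide has moved classes from one layer to another. No single colored homology is invariant under it.
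\end{ex}

\begin{ex}\label{ex:lens}
\textbf{Lens spaces.} Let $K$ be the unknot with framing $p<0$. Its complement is a solid torus, in whose skein module $L$ is a polynomial $j_L(z)$ in the core. Then $J_n=j_L(-A^{2n}-A^{-2n})$. Write
\[
(x-x^{-1})^2j_L(-x-x^{-1})=\sum_ug_ux^u.
\]
The summand of \eqref{eq:Zsum} is even in $n$ and vanishes at $n=0$. Completing the square gives
\[
Z(K,L)=\frac{(-A)^{-p}}{2(A^2-A^{-2})^2}\sum_ug_uA^{-u^2/p}\sum_{n\in\Z}(-1)^{pn}A^{(pn+u)^2/p}.
\]
The inner sum is a theta function that depends only on $u$ modulo $2p$. The substitution $x^u\mapsto A^{-u^2/p}$, restricted to a residue class, is the Laplace transform of \cite{GM}. So for these lens spaces, $Z$ is a combination of the series given by the Gukov--Manolescu formula, with theta functions as coefficients.
\end{ex}

\section{Discussion}\label{sec:discussion}

\subsection{The Series $\hat Z$}
The Gukov--Manolescu formula integrates the invariant of the knot complement against a Gaussian in the highest weight of a Verma module. Our series sums it against a Gaussian over the dominant integral weights. Example \ref{ex:lens} relates the two for the unknot. We have not categorified the individual series $\hat Z_b$. This would call for a version of $\omega$ built from the Verma strands of \cite{Gui}. Lemma \ref{lem:absorb} suggests looking for it as the right adjoint of the functor that evaluates such strands on the unknot.

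\subsection{Other Open Questions}
The homology $\cH(K,L)$ is defined for every framed link, and hence for links in every closed oriented 3-manifold. We have proved finiteness only for links $K$ that are admissible after handle slides. We have computed radial limits only for large surgeries on knots.

By Theorem \ref{thm:inv}, $\cH$ depends only on the 4-dimensional 2-handlebody described by $K$, up to handle slides. We have not shown that it is invariant under all diffeomorphisms of that 4-manifold. Adding a copy of $U$ tensors it with $\cH(U,\emptyset)$, and it would be interesting to remove this factor at the level of vector spaces. Finally, other coefficient fields would require a version of Section \ref{sec:compl} that keeps track of signs.

\end{document}
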